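\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.8cm,right=2.8cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\title{Knot types of closed geodesics in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that an Anosov metric on a compact three-dimensional manifold,
for example a metric of negative curvature, is determined up to isometry
and scaling by the knot types of its closed geodesics. If two such metrics
are not homothetic, then in all but an exponentially small proportion of
the free homotopy classes their closed geodesics are neither isotopic nor
concordant. The number of crossing changes separating them is at least
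quadratic in the length. It follows that no non-trivial deformation of an
Anosov metric keeps all closed geodesics simple, although simplicity is a
generic property.
\end{abstract}
\maketitle

\section{Results}

Throughout, $M$ is a compact, connected and orientable manifold of
dimension three without boundary, and all metrics are Riemannian and of
class $C^\infty$. A closed geodesic is \emph{prime} if it does not cover a
shorter one, and \emph{simple} if it is an embedded circle.
Rademacher~\cite{Ra} proved that in dimensions $\ge3$ the prime closed
geodesics of a generic metric are simple and pairwise disjoint. In
dimension three a generic metric therefore defines a family of knots. We
ask how much of the metric these knots remember.

A metric is called \emph{Anosov} if its geodesic flow is an Anosov flow.
This is an open condition, and it holds for every metric of negative
sectional curvature. A non-trivial free homotopy class of loops is
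\emph{primitive} if it is not a proper multiple of another class. An
Anosov metric has exactly one closed geodesic in each primitive class, and
these are its prime closed geodesics. For two Anosov metrics $g_0,g_1$ we
denote the closed geodesics in the class $\alpha$ by $c_0(\alpha)$ and
$c_1(\alpha)$. We write $L(\alpha)$ for the $g_0$-length of $c_0(\alpha)$,
and $N(t)$ for the number of primitive classes with $L(\alpha)\le t$.

The metrics $g_0,g_1$ are \emph{homothetic} if $f^*g_1=\lambda g_0$ for a
constant $\lambda>0$ and a diffeomorphism $f$ homotopic to the identity.
Two closed curves are \emph{isotopic} if an ambient isotopy of $M$ carries
the first to a reparametrization of the second. The curves need not be
simple for this definition. Two simple closed curves are \emph{concordant}
if they are the ends of a topologically embedded annulus in
$M\times[0,1]$, whose interior lies in $M\times(0,1)$. A \emph{crossing}
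of a homotopy $h:S^1\times[0,1]\longrightarrow M$ is a pair $(s,\{t,t'\})$
with $0<s<1$, $t\ne t'$ and $h(t,s)=h(t',s)$.

Our main result is a global rigidity theorem.

\begin{theorem}\label{thm:one}
Let $g_0,g_1$ be Anosov metrics on $M$. Then exactly one of the following
statements holds.

\smallskip
(a) The metrics are homothetic, and $c_0(\alpha)$ is isotopic to
$c_1(\alpha)$ for every primitive class $\alpha$.

\smallskip
(b) There are constants $\delta,C>0$ and a set $\mathcal E$ of primitive
classes with
\begin{equation}\label{eq:exceptional}
\#\{\alpha\in\mathcal E\,;\,L(\alpha)\le t\}\le Ce^{-\delta t}N(t)
\end{equation}
for all $t$, such that for every primitive class $\alpha\notin\mathcal E$:
\begin{itemize}
\item[(i)] the curves $c_0(\alpha)$ and $c_1(\alpha)$ are not isotopic;
\item[(ii)] if both are simple, they are not concordant;
\item[(iii)] every homotopy from $c_0(\alpha)$ to $c_1(\alpha)$ has at
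least $\delta L(\alpha)^2$ crossings.
\end{itemize}

\smallskip
In particular, an Anosov metric on $M$ is determined up to homothety by
the set of isotopy classes of its prime closed geodesics.
\end{theorem}

No pinching is assumed, the metrics need not be close, and no lengths are
compared. For example, a negatively curved metric on a hyperbolic
$3$-manifold has constant curvature as soon as a positive proportion of
its closed geodesics have the same knot type as the hyperbolic ones.

One may compare this with the conjecture of Burns and Katok~\cite{BK} that
a negatively curved metric is determined by the marked lengths of its
closed geodesics. That was proved for surfaces by Otal~\cite{Ot} and
Croke~\cite{Cr}. For higher dimensions see Hamenst\"adt~\cite{Ha}, where
one metric is locally symmetric, and Guillarmou and Lefeuvre~\cite{GL},
where the metrics are close. Theorem~\ref{thm:one} replaces the real
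number attached to each class by a discrete topological invariant. We know
of no earlier rigidity result of this kind.

The proof has three steps. In Section~\ref{sec:crossing} we define an
integer that compares the relative position of two geodesics in the
universal covering for the two metrics. If it always vanishes, geodesics
that meet for $g_0$ also meet for $g_1$. In Section~\ref{sec:intersection}
we show that the correspondence between geodesics is then induced by a map
of points. In Section~\ref{sec:maps} we prove that this map is smooth and
a homothety. If on the other hand the integer is non-zero for one pair of
geodesics, then almost every long closed geodesic follows this pair many
times.

Several ingredients have predecessors. The integer is a version of the
equivariant intersection numbers used for knots in $3$-manifolds by
Schneiderman~\cite{Sch}. Recovering points from concurrent geodesics is
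the strategy of Otal's proof, and for lines in projective space the
corresponding statement is classical, cf.\ Chow~\cite{Ch}. Smoothness of
maps preserving geodesics goes back to Brickell~\cite{Br}; we give a
direct proof in the spirit of Hawking, King and McCarthy~\cite{HKM}. The
passage from a diffeomorphism preserving geodesics to a homothety is due
to Matveev and Topalov~\cite{MT}.

Theorem~\ref{thm:one} also describes the generic set found in~\cite{Ra}.
Let $\mathcal A$ be the space of Anosov metrics on $M$ with the
$C^r$-topology, $2\le r\le\infty$. Let $\mathcal S\subset\mathcal A$
consist of the metrics all of whose prime closed geodesics are simple.

\begin{theorem}\label{thm:two}
(a) Every connected subset of $\mathcal S$ consists of mutually homothetic
metrics.

\smallskip
(b) Let $g_s$, $s\in[0,1]$, be a continuous path in $\mathcal A$ whose
endpoints are not homothetic. Then for every primitive class outside a set
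satisfying \eqref{eq:exceptional}, the closed geodesic of $g_s$ in this
class has a self-intersection for some $s\in(0,1)$.

\smallskip
(c) The complement of $\mathcal S$ is dense in $\mathcal A$.
\end{theorem}

So in dimension three the word \emph{generic} in the theorem of~\cite{Ra}
cannot be strengthened to \emph{open and dense}.

For the hyperbolic metric, Luo and Markovi\'c~\cite{LM} and Han and
Yang~\cite{HY} recently proved that asymptotically almost all closed
geodesics are simple. Chinburg and Reid~\cite{CR} gave hyperbolic
$3$-manifolds in which all of them are simple. These results, like that
of~\cite{Ra}, say that closed geodesics are knots. They do not compare the
knots of different metrics.

We do not settle whether every compact Riemannian manifold carries a
simple closed geodesic, and we prove nothing for metrics that are not
Anosov. Other dimensions are discussed in Remark~\ref{rem:dimensions}.

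\section{Crossing numbers of geodesics}\label{sec:crossing}

Let $X$ be the universal covering of $M$ and $\Gamma$ the group of deck
transformations. We lift $g_0,g_1$ to $X$ and denote by $d$ the distance
of $g_0$. We write $SX$ and $SM$ for the unit tangent bundles of $g_0$,
and $\pi$ for their projections. Geodesics in $X$ are always complete.

We use the following standard facts about Anosov metrics. For (A1)--(A3)
see \cite{Kl}, \cite{Eb} and the survey~\cite{Kn}.

\smallskip
\noindent(A1) There are no conjugate points, and $X$ is diffeomorphic to
$\R^3$. Two distinct points of $X$ lie on exactly one $g_i$-geodesic. It
is minimizing and depends smoothly on the two points.

\smallskip
\noindent(A2) The space $X$ is Gromov hyperbolic, and its boundary
$\partial X$ is the same for both metrics. We call an ordered pair $l$ of
distinct points of $\partial X$ a \emph{line}. Each line $l$ is the pair
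of endpoints of exactly one oriented $g_i$-geodesic $\ell_i(l)$, which
depends continuously on $l$, and every geodesic arises in this way. The
Hausdorff distance of $\ell_0(l)$ and $\ell_1(l)$ is at most a constant
$R$. For $x\in X$ the map sending a unit vector at $x$ to the forward
endpoint of its geodesic is a homeomorphism onto $\partial X$.

Two lines are called \emph{separated} if their four endpoints are
distinct. If $(l,l')$ ranges over a compact set of separated pairs and
$D>0$, then the points within distance $D$ of both $\ell_i(l)$ and
$\ell_i(l')$ form a bounded subset of $X$.

\smallskip
\noindent(A3) An element $a\in\Gamma$ representing a primitive class
$\alpha$ translates exactly one $g_i$-geodesic. This is $\ell_i(l_a)$,
where $l_a$ is the pair of fixed points of $a$ in $\partial X$, and it
covers $c_i(\alpha)$. For $\gamma\notin\langle a\rangle$ the lines $l_a$
and $\gamma l_a$ are separated.

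\smallskip
\noindent(A4) The geodesic flow of $g_0$ has a dense orbit. Its measure of
maximal entropy $\mu$ is positive on non-empty open sets~\cite{Bo}. If
$V\subset SM$ is open and non-empty, then the primitive classes $\alpha$
whose periodic orbit spends at most the time $\mu(V)L(\alpha)/2$ in $V$
satisfy an estimate of the form \eqref{eq:exceptional}. This is the large
deviation bound for periodic orbits due to Kifer~\cite{Ki}.

\smallskip
By (A1) and (A2), two distinct geodesics that meet do so in exactly one
point, and their lines are separated. Within the set of such pairs the
intersection point depends continuously on the lines. Indeed it stays
bounded by (A2), and any limit point lies on both limiting geodesics.

Let $\mathcal O$ be the set of separated pairs $(l,l')$ with
$\ell_i(l)\cap\ell_i(l')=\emptyset$ for both $i=0$ and $i=1$. It is open
by (A2), and it is $\Gamma$-invariant.

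A \emph{track} of a line $l$ is a continuous map
$H:\R\times[0,1]\longrightarrow X$ with three properties:
$H(\cdot,0)$ parametrizes $\ell_0(l)$ by arc length, $H(t,1)\in\ell_1(l)$
for all $t$, and $d(H(t,s),H(t,0))$ is bounded.

Tracks can be chosen continuously. For $v\in SX$ let $\gamma_v$ be the
$g_0$-geodesic with initial vector $v$, and let $l_v$ be its line.
Identify $\ell_1(l_v)$ with $\R$ by arc length. Let $q(v)\in\ell_1(l_v)$
be the centre of mass of the density $y\longmapsto\max\{0,R+1-d(y,\pi
v)\}$. Then $q$ is continuous and $d(q(v),\pi v)$ is bounded. Let
$s\longmapsto H_v(t,s)$ be the $g_1$-geodesic segment from $\gamma_v(t)$
to $q(\gamma_v'(t))$. Then $H_v$ is a track of $l_v$. It depends
continuously on $v$, and its bound is independent of $v$.

Fix an identification of $X$ with $\R^3$. For $(l,l')\in\mathcal O$ and
tracks $H,H'$ of $l,l'$ consider
\begin{equation}\label{eq:F}
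F:\R^2\times[0,1]\longrightarrow\R^3\,;\qquad
F(t,t',s)=H(t,s)-H'(t',s).
\end{equation}
At a zero of $F$ the distance $d(H(t,0),H'(t',0))$ is bounded by a
constant, so the zero set is compact by (A2). There are no zeros with
$s=0$ or $s=1$. We define the \emph{crossing number} $\kappa(l,l')\in\Z$
as the mapping degree of $F$ over the point $0$.

\begin{lemma}\label{lem:kappa}
The number $\kappa(l,l')$ does not depend on the tracks. The function
$\kappa:\mathcal O\longrightarrow\Z$ is locally constant and
$\Gamma$-invariant. If $\kappa(l,l')\ne0$, then the map \eqref{eq:F} has a
zero for every choice of tracks.
\end{lemma}

\begin{proof}
A translation of the parameter $t$ does not change the degree. So let
$H,\widetilde H$ be tracks of $l$ that agree for $s=0$. Join $H(t,s)$ to
$\widetilde H(t,s)$ by the $g_1$-geodesic segment. For $s=1$ this segment
lies in $\ell_1(l)$. We obtain a homotopy through tracks with a common
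bound. The zeros of the corresponding maps \eqref{eq:F} stay in a compact
subset of $\R^2\times(0,1)$, so the degree is constant. The same applies
to $l'$.

For the tracks $H_v,H_{v'}$ the map $F$ depends continuously on $(v,v')$,
and by (A2) its zeros stay locally in a fixed compact set. Hence $\kappa$
is locally constant.

The degree of $F$ is the intersection number of
$(t,t',s)\longmapsto(H(t,s),H'(t',s))$ with the diagonal of $X\times X$.
It is therefore unchanged when an orientation preserving diffeomorphism of
$X$ is applied to both tracks. This gives the $\Gamma$-invariance. The
last statement is a basic property of the degree.
\end{proof}

The next lemma holds because $\kappa$ jumps by one when two
$g_0$-geodesics pass through each other while the corresponding
$g_1$-geodesics stay apart.

\begin{lemma}\label{lem:jump}
Assume that $\kappa$ vanishes identically. If two distinct geodesics
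$\ell_0(l)$ and $\ell_0(l')$ meet, then $\ell_1(l)$ and $\ell_1(l')$ meet.
\end{lemma}

\begin{proof}
Let $v,v'$ be the unit tangent vectors of $\ell_0(l),\ell_0(l')$ at their
common point. They are linearly independent, and $l,l'$ are separated.
Suppose that $\ell_1(l)$ and $\ell_1(l')$ are disjoint.

Choose a smooth curve $\sigma\longmapsto v_\sigma\in SX$ with $v_0=v$,
such that the derivative of $\pi v_\sigma$ at $\sigma=0$ is not in the
span of $v,v'$. For small $\sigma_0>0$ put
$Q=[0,1]\times[-\sigma_0,\sigma_0]$ and
$$
\widehat F:\R^2\times Q\longrightarrow\R^3\,;\qquad
\widehat F(t,t',s,\sigma)=H_{v_\sigma}(t,s)-H_{v'}(t',s).
$$
The zero set of $\widehat F$ is compact by (A2). Hence the restriction of
$\widehat F$ to the boundary $\R^2\times\partial Q$ has degree $0$. We
compute the contributions of the four sides of $Q$.

On the side $s=1$ there are no zeros if $\sigma_0$ is small. On the side
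$s=0$ the map is
$(t,t',\sigma)\longmapsto\gamma_{v_\sigma}(t)-\gamma_{v'}(t')$. Its only
zero with $\sigma=0$ is the origin, and there its differential is
invertible. For small $\sigma_0$ the origin is thus its only zero, and
this side contributes $\pm1$. In particular the pairs
$(l_{v_{\pm\sigma_0}},l')$ belong to $\mathcal O$, and the two remaining
sides contribute their crossing numbers with opposite signs. So these two
crossing numbers differ by $\pm1$, which is a contradiction.
\end{proof}

\section{Intersection of geodesics}\label{sec:intersection}

Geodesics that meet pairwise need not have a common point, since they may
lie in a totally geodesic surface. In our situation the topology of the
projective plane excludes this.

\begin{lemma}\label{lem:points}
Assume that $\kappa$ vanishes identically. Then there is a
$\Gamma$-equivariant homeomorphism $f:X\longrightarrow X$ with
$f(\ell_0(l))=\ell_1(l)$ for every line $l$.
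\end{lemma}

\begin{proof}
Fix $x\in X$, and let $P\cong\R P^2$ be the space of unoriented
$g_0$-geodesics through $x$. For $p\in P$ let $m(p)$ be the $g_1$-geodesic
with the same endpoints. By Lemma~\ref{lem:jump}, for $p\ne p'$ the
geodesics $m(p)$ and $m(p')$ meet in a single point $y(p,p')$. This point
depends continuously on $(p,p')$.

Fix $p_0\in P$. We claim that the function
$$
y(p_0,\cdot):P-\{p_0\}\longrightarrow m(p_0)\cong\R
$$
is constant. Otherwise there is a point $z\in m(p_0)$ strictly between two
of its values. The set
$$
K=\{p\in P\,;\,z\in m(p)\}
$$
is compact and contains $p_0$. Its complement is the preimage of
$m(p_0)-\{z\}$, so it is non-empty and disconnected.

Choose $p_1\in P-K$. For $p\in K$ the geodesic $m(p)$ passes through the
two distinct points $z$ and $y(p,p_1)$. By (A1) the continuous map
$$
K\longrightarrow m(p_1)\cong\R\,;\qquad p\longmapsto y(p,p_1)
$$
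is therefore injective. Hence $K$ is homeomorphic to a compact subset of
$\R$, and its \v Cech cohomology group $\check H^1(K;\Z_2)$ vanishes.
Duality and the exact sequence of the pair $(P,K)$ give an injection
$$
H_0(P-K;\Z_2)\cong\check H^2(P,K;\Z_2)\longrightarrow H^2(P;\Z_2)=\Z_2 .
$$
So $P-K$ is connected. This contradiction proves the claim.

Thus all geodesics $m(p)$, $p\in P$, pass through one point, which we call
$f(x)$. By construction $f$ commutes with $\Gamma$ and maps $\ell_0(l)$
into $\ell_1(l)$. Locally $f(x)$ is the intersection point of two
$g_1$-geodesics depending continuously on $x$, so $f$ is continuous. Since
$M$ is compact, $d(x,f(x))$ is bounded and $f$ is proper.

Suppose that $f(x)=f(x')$ with $x\ne x'$. Choose $\eta\in\partial X$ which
is not an endpoint of the $g_0$-geodesic through $x$ and $x'$. The
$g_0$-geodesics through $x$ and through $x'$ with forward endpoint $\eta$
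are distinct. But both correspond to the unique $g_1$-geodesic through
$f(x)$ with forward endpoint $\eta$, which contradicts (A2).

So $f$ is injective. By invariance of domain and properness it is a
homeomorphism of $X$. The set $f(\ell_0(l))$ is a connected subset of
$\ell_1(l)$ which is unbounded in both directions, so it is all of
$\ell_1(l)$.
\end{proof}

\section{Maps preserving geodesics}\label{sec:maps}

We begin with a regularity statement for a functional equation.

\begin{lemma}\label{lem:functional}
Let $D_0,D_1$ be smooth functions near $0\in\R^3$ which vanish at $0$, and
all of whose first partial derivatives at $0$ are non-zero. Let
$f_1,f_2,f_3$ be homeomorphisms of $\R$ fixing $0$. Assume that near the
origin
$$
D_0(t_1,t_2,t_3)=0\quad\Longrightarrow\quad
D_1\bigl(f_1(t_1),f_2(t_2),f_3(t_3)\bigr)=0 .
$$
Then $f_1,f_2,f_3$ are smooth near $0$.
\end{lemma}

\begin{proof}
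Solving both equations for the third variable gives
\begin{equation}\label{eq:functional}
f_3\bigl(A(t_1,t_2)\bigr)=B\bigl(f_1(t_1),f_2(t_2)\bigr)
\end{equation}
near the origin. Here $A,B$ are smooth, and their partial derivatives
$A_1,A_2,B_1,B_2$ do not vanish.

The monotone function $f_3$ is differentiable almost everywhere. Given a
small $t_1$, we can therefore choose a small $t_2$ such that $f_3$ is
differentiable at $A(t_1,t_2)$. Keep $t_2$ fixed and solve
\eqref{eq:functional} for the first argument of $B$. This expresses
$f_1(t)$ as a smooth function of $f_3(A(t,t_2))$, so $f_1$ is
differentiable at $t_1$. The hypotheses are symmetric in the three
indices. Hence all three functions are differentiable at every point near
$0$.

Now differentiate \eqref{eq:functional} with respect to $t_1$ and to
$t_2$, and eliminate $f_3'$. For $t_2=0$ we obtain
$$
f_1'(t_1)=f_2'(0)\,\frac{A_1(t_1,0)}{A_2(t_1,0)}\,
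\frac{B_2(f_1(t_1),0)}{B_1(f_1(t_1),0)} .
$$
This is an ordinary differential equation for $f_1$ with smooth right hand
side, so $f_1$ is smooth near $0$. By symmetry so are $f_2$ and $f_3$.
\end{proof}

\begin{lemma}\label{lem:smooth}
The homeomorphism $f$ of Lemma~\ref{lem:points} is a diffeomorphism.
\end{lemma}

\begin{proof}
For either metric, call $(y_1,y_2,y_3,y_4)\in X^4$ a \emph{cross} if the
following holds: $y_1\ne y_2$ and $y_3\ne y_4$, the geodesic $\ell$
through $y_1,y_2$ differs from the geodesic $\ell'$ through $y_3,y_4$, and
$\ell,\ell'$ meet in a point $z$ different from all $y_j$. The map $f$
induces a bijection from the $g_0$-crosses to the $g_1$-crosses.

Near a given cross, the set of crosses is the zero set of a smooth
function $D$ on $X^4$. To see this, parametrize the two geodesics
affinely, so that they depend smoothly on the points $y_j$. The equation
$\ell(a)-\ell'(b)=0$ has three components. Two of them can be solved for
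$(a,b)$ near $z$, since the tangents at $z$ are independent. The remaining
component is $D$.

Let $\omega_j\in T^*_{y_j}X$ be the partial differential of $D$ with
respect to $y_j$. Let $e\ne0$ be a covector at $z$ which annihilates the
tangents of $\ell$ and $\ell'$. Up to a non-zero factor,
\begin{equation}\label{eq:omega}
\omega_1(w)=e\bigl(J_w(z)\bigr),
\end{equation}
where $J_w$ is the Jacobi field along $\ell$ with $J_w(y_1)=w$ and
$J_w(y_2)=0$. Analogous formulas hold for the other $\omega_j$. As there
are no conjugate points, $w\longmapsto J_w(z)$ is an isomorphism which
preserves the tangent direction of $\ell$. This has two consequences.
\begin{itemize}
\item[(1)] All $\omega_j$ are non-zero.
\item[(2)] If $\ell,y_1,y_2,z$ are given and $w$ is not tangent to $\ell$,
then $\omega_1(w)\ne0$ for an open and dense set of geodesics $\ell'$
through $z$.
\end{itemize}
By (A2), $f$ induces a homeomorphism from the space of $g_0$-geodesics
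through a point $x$ to the space of $g_1$-geodesics through $f(x)$. Open
and dense conditions on such a geodesic can therefore be imposed for both
metrics at once. We say that a $g_0$-geodesic $\sigma$ through the point
$y_j$ of a $g_0$-cross is \emph{transversal} if $\omega_j$ does not vanish
on its tangent, and if the same holds for $f(\sigma)$ and the image cross.

\smallskip
\emph{Step 1: $f$ is smooth along each geodesic.} Let $\sigma_1$ be a
$g_0$-geodesic and $y_1\in\sigma_1$. By (2) we can complete $y_1$ to a
cross for which $\sigma_1$ is transversal. By (1) there are transversal
geodesics $\sigma_2$ through $y_2$ and $\sigma_3$ through $y_3$.
Parametrize $\sigma_j$ and $f(\sigma_j)$ by arc length, starting at $y_j$
and $f(y_j)$. Then $f|\sigma_j$ is given by a homeomorphism $f_j$ of $\R$
fixing $0$. Keep $y_4$ and $f(y_4)$ fixed, and restrict the functions $D$
of the two metrics to these geodesics. The hypotheses of
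Lemma~\ref{lem:functional} hold, so $f_1$ is smooth near $0$.

\smallskip
\emph{Step 2: $f$ is smooth.} Let $(y_1,\ldots,y_4)$ be any $g_0$-cross,
and let $\sigma_2$ be a transversal geodesic through $y_2$. The implicit
function theorem gives a smooth function $T_0$ near $y_1$ such that
$(y,\sigma_2(T_0(y)),y_3,y_4)$ is a cross. In the same way the image cross
and $f(\sigma_2)$ define a smooth function $T_1$ near $f(y_1)$. Its
differential at $f(y_1)$ is a non-zero multiple of the covector $\omega_1$
of the image cross. By uniqueness,
$$
T_1\circ f=f_2\circ T_0
$$
near $y_1$, and the right hand side is smooth by Step 1.

By (2) the covectors $\omega_1$ of all $g_1$-crosses with first point
$f(y_1)$ have no common kernel. Hence three functions of the form $T_1$
are local coordinates at $f(y_1)$, and $f$ is smooth near $y_1$. The same
argument applies to $f^{-1}$.
\end{proof}

\begin{lemma}\label{lem:homothety}
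If $\kappa$ vanishes identically, then $g_0$ and $g_1$ are homothetic.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:points} and~\ref{lem:smooth} the map $f$ descends to a
diffeomorphism of $M$, again denoted by $f$. Joining $x$ to $f(x)$ by
geodesic segments in $X$ shows that it is homotopic to the identity. The
metrics $g_0$ and $\overline g=f^*g_1$ have the same unparametrized
geodesics. For any two such metrics in dimension $n$, the function
$$
I(v)=\left(\frac{\det g_0}{\det\overline g}\right)^{2/(n+1)}
\overline g(v,v)
$$
is constant along the orbits of the geodesic flow of $g_0$. This is
Painlev\'e's integral, cf.~\cite{MT}. By (A4) it is constant on $SM$.
Hence $\overline g=u\,g_0$ for a positive function $u$. For $n=3$ we get
$I=u^{-1/2}$ on $SM$, so $u$ is constant.
\end{proof}

\section{Proof of Theorems~\ref{thm:one} and~\ref{thm:two}}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
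Statements (a) and (b) exclude each other, since
\eqref{eq:exceptional} implies that some primitive class lies outside
$\mathcal E$.

Suppose that $f^*g_1=\lambda g_0$ with $f$ homotopic to the identity. Then
$f$ maps $c_0(\alpha)$ to $c_1(\alpha)$. The manifold $M$ is aspherical
with word hyperbolic fundamental group, so it carries a hyperbolic metric
by Perelman's geometrization theorem. On a closed hyperbolic $3$-manifold
a diffeomorphism homotopic to the identity is isotopic to the
identity~\cite{GMT}. Thus (a) holds. This is the only place where these
two theorems are used.

Now suppose that the metrics are not homothetic. By
Lemma~\ref{lem:homothety} there is a pair in $\mathcal O$ with non-zero
crossing number. By Lemma~\ref{lem:kappa} there are non-empty, open and
relatively compact sets $U,U'\subset SX$ with
\begin{equation}\label{eq:UU}
(l_w,l_{w'})\in\mathcal O\quad\text{and}\quad\kappa(l_w,l_{w'})\ne0
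\qquad\text{for all }w\in\overline U,\ w'\in\overline{U'} .
\end{equation}
Let $V,V'$ be the images of $U,U'$ in $SM$, and put
$\epsilon=\min\{\mu(V),\mu(V')\}/2$. Let $\mathcal E$ be the set of
primitive classes $\alpha$ whose periodic orbit spends at most the time
$\epsilon L(\alpha)$ in $V$, or at most this time in $V'$. By (A4) the set
$\mathcal E$ satisfies \eqref{eq:exceptional}.

Let $\alpha\notin\mathcal E$ be represented by $a\in\Gamma$, and write
$L=L(\alpha)$. We call a double coset $\langle a\rangle\gamma\langle
a\rangle$ \emph{essential} if $(l_a,\gamma l_a)\in\mathcal O$ and
$\kappa(l_a,\gamma l_a)\ne0$. This does not depend on the representative
$\gamma$, and it implies $\gamma\notin\langle a\rangle$.

\smallskip
\emph{Counting essential double cosets.} Choose $x_0\in X$ and $D>0$ such
that $\pi U$ and $\pi U'$ lie in the ball of radius $D$ around $x_0$. A
geodesic of $X$ is minimizing, so its tangent vector spends at most the
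time $2D$ in $U$. Hence at least $\epsilon L/(2D)$ of the lines
$\gamma l_a$, $\gamma\in\Gamma/\langle a\rangle$, have a $g_0$-geodesic
with a tangent vector in $U$. The same holds for $U'$.

This gives at least $\epsilon^2L^2/(4D^2)$ ordered pairs
$(l,l')=(\gamma l_a,\gamma' l_a)$ of the form occurring in \eqref{eq:UU}.
Each of them determines the essential double coset of
$\gamma^{-1}\gamma'$. Two pairs determine the same double coset exactly
when they lie in the same $\Gamma$-orbit.

If both $(l,l')$ and $(\tau l,\tau l')$ are among these pairs, with
$\tau\in\Gamma$, then $\tau^{-1}x_0$ lies within distance $D$ of
$\ell_0(l)$ and of $\ell_0(l')$. By (A2) and \eqref{eq:UU} such points lie
in a bounded set independent of $\alpha$. So there are at most $k$
possibilities for $\tau$, with $k$ independent of $\alpha$. We conclude
that there are at least
\begin{equation}\label{eq:count}
\frac{\epsilon^2}{4D^2k}\,L^2
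\end{equation}
essential double cosets. In particular there is at least one.

\smallskip
\emph{Proof of (iii).} Let $h:\R/L\Z\times[0,1]\longrightarrow M$ be a
homotopy from $c_0(\alpha)$ to $c_1(\alpha)$. After a reparametrization we
may assume that $h(\cdot,0)$ has unit speed. Lift $h$ to a map $H$ with
$H(t+L,s)=aH(t,s)$ which starts at $\ell_0(l_a)$. The curve $H(\cdot,1)$
runs along a $g_1$-geodesic translated by $a$, which is $\ell_1(l_a)$ by
(A3). So $H$ is a track of $l_a$, and $\gamma H$ is a track of
$\gamma l_a$.

If the double coset of $\gamma$ is essential, then by
Lemma~\ref{lem:kappa} there are $t,t'\in\R$ and $0<s<1$ with
\begin{equation}\label{eq:zero}
H(t,s)=\gamma H(t',s).
\end{equation}
Since $\Gamma$ acts freely and $\gamma\notin\langle a\rangle$, we have
$t\not\equiv t'$ modulo $L$. Thus $(s,\{t,t'\})$ is a crossing of $h$. The
number $s$ and the ordered pair of residues of $t,t'$ determine the double
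coset of $\gamma$. So the number of crossings is at least half the number
in \eqref{eq:count}. This proves (iii), after decreasing $\delta$ if
necessary.

\smallskip
\emph{Proof of (i).} Suppose that an ambient isotopy $\psi_s$ carries
$c_0(\alpha)$ to $c_1(\alpha)$. It lifts to homeomorphisms
$\widetilde\psi_s$ of $X$ which commute with $\Gamma$, with
$\widetilde\psi_0=\mathrm{id}$. Then $H(t,s)=\widetilde\psi_s(H(t,0))$,
where $H(\cdot,0)$ parametrizes $\ell_0(l_a)$, is a track of $l_a$.
Equation~\eqref{eq:zero} now gives $H(t,0)=\gamma H(t',0)$. This is
impossible for $(l_a,\gamma l_a)\in\mathcal O$. So there is no essential
double coset, which is a contradiction.

\smallskip
\emph{Proof of (ii).} Let
$(h,S):\R/L\Z\times[0,1]\longrightarrow M\times[0,1]$ be a concordance,
with $h(\cdot,0)$ of unit speed. Lift $h$ to a track $H$ as above, and let
the double coset of $\gamma$ be essential. For $\theta\in[0,1]$ put
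$S_\theta(t,s)=(1-\theta)S(t,s)+\theta s$ and
$$
G_\theta(t,s,t',s')=\bigl(H(t,s)-\gamma H(t',s'),\
S_\theta(t,s)-S_\theta(t',s')\bigr)\in\R^4 .
$$
By (A2) the zeros of the maps $G_\theta$ lie in a fixed compact set. They
avoid the boundary: the function $S_\theta$ takes the values $0$ and $1$
only for $s=0$ and $s=1$ respectively, and
$(l_a,\gamma l_a)\in\mathcal O$. So all $G_\theta$ have the same degree.

The map $G_0$ has no zero, because $(h,S)$ is injective and
$\gamma\notin\langle a\rangle$. The last component of $G_1$ is $s-s'$.
Deforming $s'$ linearly into $s$ in its first component does not change
the zero set, and shows that $G_1$ has degree
$\pm\kappa(l_a,\gamma l_a)\ne0$. This contradiction proves (ii).

\smallskip
Finally, isotopic curves are freely homotopic. So two metrics with the
same set of isotopy classes of prime closed geodesics have isotopic closed
geodesics in every primitive class, and they cannot satisfy (b).
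\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For $g\in\mathcal A$ the closed geodesic $c_g(\alpha)$ is hyperbolic, and
it is unique in its class. Hence it depends continuously on $g$ in the
$C^1$-topology.

(a) Embedded curves that are $C^1$-close are isotopic. So for each
$\alpha$ the isotopy class of $c_g(\alpha)$ is locally constant on
$\mathcal S$, and thus constant on a connected subset. Now apply
Theorem~\ref{thm:one}.

(b) The curves $c_{g_s}(\alpha)$ form a homotopy from $c_0(\alpha)$ to
$c_1(\alpha)$. By Theorem~\ref{thm:one}(b)(iii) it has a crossing if
$\alpha\notin\mathcal E$.

(c) Let $g\in\mathcal A$. Choose primitive classes $\alpha,\beta$ and a
point of $c_g(\alpha)$ which does not lie on $c_g(\beta)$. Let $\rho\ge0$
be a smooth function which is positive at this point and vanishes near
$c_g(\beta)$. For small $s\ge0$ the metrics $g_s=(1+s\rho)g$ are Anosov.
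The length of $c_{g_s}(\beta)$ is constant, while the length of
$c_{g_s}(\alpha)$ has positive derivative at $s=0$. The ratio of these two
lengths is the same for homothetic metrics. So $g_s$ is not homothetic to
$g$ for small $s>0$. By (b) there are arbitrarily small parameters $s$
with $g_s\notin\mathcal S$.
\end{proof}

\begin{remark}[Linking numbers]
For two null-homologous classes $\alpha,\beta$ represented by $a,b$, whose
geodesics are disjoint for both metrics, the difference of the two linking
numbers is, up to sign, the sum of the numbers $\kappa(l_a,\gamma l_b)$
over the double cosets $\langle a\rangle\gamma\langle b\rangle$. Our proof
uses the individual terms, which might cancel in this sum. We do not know
whether the ordinary linking numbers alone determine the metric.
\end{remark}

\begin{remark}[Other dimensions]\label{rem:dimensions}
Theorem~\ref{thm:one} is special to dimension three. In dimensions $\ge4$
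freely homotopic smooth embedded circles are isotopic. By~\cite{Ra} any
two generic Anosov metrics on such a manifold therefore have isotopic
closed geodesics in every primitive class. On a surface, too, freely
homotopic essential simple closed curves are isotopic, so the simple
closed geodesics carry no information of this kind. For the dependence of
the configuration of non-simple closed geodesics on the metric of a
surface see Hass and Scott~\cite{HS}.
\end{remark}

\end{document}
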